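\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]
\newtheorem{Rmk}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\vv}{\mathsf v}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\osc}{osc}

\title[Partially dissipative systems beyond shock formation]{Partially dissipative hyperbolic systems beyond shock formation: hypocoercivity, partial regularity and relaxation limits}
\author{Claude}
\date{Autonomous unpublished manuscript}

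\begin{document}

\begin{abstract}
We study arbitrary bounded entropy solutions of partially dissipative hyperbolic systems in any space dimension. We prove that a hypocoercive estimate holds in every $L^p$, with no smallness and no regularity, if and only if the Shizuta--Kawashima condition holds and the equilibrium manifold has a qualitative rigidity property. Rigidity is automatic at small amplitude, and we verify it at any amplitude for several classical models. We show that an entropy solution which is close to an equilibrium in local averages is exponentially close to a classical solution. We then justify the diffusive relaxation limit for general quasilinear systems, with no assumption on the limit: outside a closed set of zero $d$-dimensional parabolic measure, the solutions are smooth up to errors of size $e^{-c/\e}$. Finally, we extend the zero relaxation limit of Chen, Levermore and Liu from $2\times2$ to $n\times n$ systems.
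\end{abstract}

\maketitle

\section*{Introduction}

This paper is about weak solutions of $n$-component systems of balance laws in $\R^d$, $d\geq1$:
\begin{equation}\label{sys}
\pa_tU+\sum_{k=1}^d\pa_kF^k(U)=\frac{S(U)}\e .
\end{equation}
Here $\e>0$ is a relaxation time. The source $S$ dissipates a strictly convex entropy but vanishes on a whole manifold of equilibria, so that only part of $U$ is directly damped. The standard example is the Euler system with friction,
\begin{equation}\label{euler}
\pa_t\rho+\dv(\rho\vv)=0,\qquad \pa_t(\rho\vv)+\dv(\rho\vv\otimes\vv)+\nabla P(\rho)=-\e^{-1}\rho\vv,\qquad P'>0 .
\end{equation}

\medbreak
Small smooth perturbations of an equilibrium are well understood. Shizuta and Kawashima \cite{SK} found the algebraic condition (SK) under which the damping reaches all components. Combined with the entropy, it yields global classical solutions \cite{HN,Yong,KY} and decay rates \cite{BHN}. Beauchard and Zuazua \cite{BZ} recast it as hypocoercivity, and Xu and Kawashima \cite{XK} reached the critical regularity. Crin-Barat and Danchin \cite{CBD} allowed the low frequencies to lie in $L^p$-type spaces, obtained bounds uniform in $\e$, and deduced a rate for the convergence of \eqref{euler} to the porous media equation. Related results cover general systems, ill-prepared data and time-dependent relaxation \cite{PW,Dan,CPS,CSZ}, as well as large smooth data for particular models \cite{PSX}.

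All these works differentiate the equations, so they do not apply once shocks have formed. An entropy solution comes with a single estimate, the entropy inequality, which controls only its distance to the equilibrium manifold.

\medbreak
Accordingly, the known relaxation limits for weak solutions rely on special structure. In the diffusive scaling, compensated compactness was used by Marcati and Milani \cite{MM} in one dimension, by Marcati and Rubino \cite{MR} under structural assumptions on the fluxes, and by Donatelli and Marcati \cite{DM} for multi-dimensional semilinear systems with a Kawashima-type condition. In the hyperbolic scaling, Chen, Levermore and Liu \cite{CLL} set up the general framework and proved convergence beyond shocks for $2\times2$ systems. Larger systems were treated for particular models, notably with linear principal part \cite{Tz,Serre,Bia}. The relative entropy method \cite{Tz2,LT} handles weak solutions in any dimension, but it needs a smooth solution of the limit system.

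\medbreak
Our aim is a theory for \emph{all bounded entropy solutions of general systems}. It starts from a nonlinear, qualitative companion to (SK), which we call (R): approximate solutions that stay at equilibrium on larger and larger domains must be asymptotically constant. Near a given state, (R) follows from (SK). We prove four results.
\begin{itemize}
\item Conditions (SK) and (R) together are \emph{equivalent} to the hypocoercive estimate in the $L^p$ framework, at any amplitude (Theorem \ref{T1}).
\item An entropy solution that is close to an equilibrium in local averages differs from a \emph{classical} solution by $O(e^{-c/\e})$ (Theorem \ref{T2}).
\item The diffusive limit holds for large and rough solutions, with a partial regularity statement that is uniform in $\e$ (Theorem \ref{T3}).
\item The hyperbolic limit holds beyond shocks for $n\times n$ systems, whenever the equilibrium system falls under the classical compactness theorems (Theorem \ref{T4}).
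\end{itemize}
To our knowledge, these statements are new for general quasilinear systems even at small amplitude, where they need only the entropy structure and (SK).

These are theorems about given solutions. We assume that the solutions exist and take values in a fixed compact set of states, which for \eqref{euler} excludes vacuum. Existence and uniform $L^\infty$ bounds are open in general, and we do not address them.

\medbreak
Section \ref{s1} gives the assumptions and the statements, and Section \ref{s2} outlines the arguments. Theorems \ref{T1} and \ref{T2} are proved in Sections \ref{s3} and \ref{s4}, and the two relaxation limits in Section \ref{s5}. The Appendix contains some tools and the verification of (R) on examples.

\section{Hypotheses and results}\label{s1}

Write $U=(u,v)\in\R^{n_1}\times\R^{n_2}$, $\pi U=u$ and $F^k=(F^k_1,F^k_2)$. All nonlinearities are smooth on a convex open set $\cO\subset\R^n$. We use the space-time variable $z=(t,x)\in\R^D$, $D=d+1$, and set
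$$\pa_0=\pa_t,\qquad F^0(U)=U,\qquad \Div F(U)=\sum_{k=0}^d\pa_kF^k(U).$$
The following assumptions, in the spirit of \cite{CLL,KY,Yong2}, are made throughout.
\begin{enumerate}
\item[(H1)] There are an entropy $\eta=J^0$ with $D^2\eta>0$ and fluxes $J^k$ with $DJ^k=D\eta\,DF^k$. In particular the matrices $D^2\eta\,DF^k$ are symmetric.
\item[(H2)] With $w=\nabla_v\eta$, we have $S(U)=(0,-L(U)w(U))$, where $L+L^T>0$.
\item[(H3)] For each $u\in\pi\cO$ there is an \emph{equilibrium} $E(u)\in\cO$ with $\pi E(u)=u$ and $w(E(u))=0$.
\end{enumerate}
By convexity $E$ is unique and smooth. Any compact subset of $\cO$ lies in a compact convex set $K\subset\cO$ with $E(\pi K)\subset K$. The letter $K$ always denotes such a set, and constants may depend on it. On $K$ we have
$$|S(U)|\simeq|w(U)|\simeq|U-E(u)|.$$
An \emph{entropy solution} is a weak solution of \eqref{sys} with values in some $K$ such that
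\begin{equation}\label{ent}
\Div J(U)\leq-\e^{-1}L(U)w(U)\cdot w(U)\quad\hbox{in the sense of distributions.}
\end{equation}

\begin{Def}
Condition (SK) holds at an equilibrium $\bar U$ if, for every $\zeta\in\R^D\setminus\{0\}$, the relations $Dw(\bar U)a=0$ and $\sum_{k=0}^d\zeta_kDF^k(\bar U)a=0$ force $a=0$. It holds on $\cO$ if it holds at every equilibrium.
\end{Def}

\begin{Def}
Condition (R) holds on $\cO$ if the following is true. Let $U_j$ be functions with values in a fixed $K$, defined on cubes exhausting $\R^D$, such that
$$w(U_j)\to0\quad\hbox{and}\quad\Div F(U_j)\to0\quad\hbox{in }L^s_\loc(\R^D)\ \hbox{ for some }s>1 .$$
Then a subsequence of $(U_j)$ converges in $L^1_\loc(\R^D)$ to a constant.
\end{Def}

No estimate is required in (R), so it can be checked by soft arguments.

\begin{Prop}\label{examples}
Conditions (SK) and (R) hold in each of the following cases.
\begin{enumerate}
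\item[(a)] (Small amplitude.) Condition (SK) holds at one equilibrium, and $\cO$ is replaced by a suitable small neighborhood of it.
\item[(b)] (Friction.) We have $v=(v_1,\dots,v_d)\in(\R^{n_1})^d$, $E(u)=(u,0)$ and
$$F^k(E(u))=\bigl(0,\delta_{1k}b(u),\dots,\delta_{dk}b(u)\bigr)\quad(1\leq k\leq d),\qquad Db+Db^T>0.$$
\item[(c)] (Discrete Boltzmann equations.) The system is a discrete velocity model with reversible binary collisions on $(0,\infty)^n$, and (SK) holds at one Maxwellian.
\item[(d)] (One dimension.) We have $d=1$, and for each $K$ there are $c>0$ and a skew-symmetric matrix $\Theta$ such that $\Theta(U-U')\cdot(F^1(U)-F^1(U'))\geq c|U-U'|^2$ for all equilibria $U,U'\in K$.
\end{enumerate}
\end{Prop}

Case (b) contains \eqref{euler} on $\{\rho>0\}$. It also contains mixtures of barotropic gases in which each gas is subject to friction with the medium and with the other gases. Case (d) contains the full Euler system with thermal relaxation, in Lagrangian form:
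\begin{equation}\label{thermal}
\pa_t\tau-\pa_x\vv=0,\qquad\pa_t\vv+\pa_xp=0,\qquad\pa_t\Bigl(\frac{\vv^2}2+c_v\vartheta\Bigr)+\pa_x(p\vv)=\frac{1-\vartheta}\e,\qquad p=\frac\vartheta\tau .
\end{equation}

Cubes are open with edges parallel to the axes. We denote by $\ell(Q)$ the side of $Q$ and by $\lambda Q$ its concentric dilate, and we set
$$\varphi_Q=\fint_Q\varphi,\qquad[\varphi]_{s,Q}=\Bigl(\fint_Q|\varphi|^s\Bigr)^{1/s},\qquad\osc(\varphi,Q)=[\varphi-\varphi_Q]_{1,Q}.$$

Our first result characterizes hypocoercivity at arbitrary amplitude.

\begin{Thm}\label{T1}
The following assertions are equivalent.
\begin{enumerate}
\item[(i)] Conditions (SK) and (R) hold on $\cO$.
\item[(ii)] For every $K$ and $p\in(1,\infty)$ there is a constant $C$ such that
\begin{equation}\label{main}
\|U(\cdot+h)-U\|_{L^p(Q)}\leq C\Bigl(\|w(U)\|_{L^p(2Q)}+|h|\,\|\Div F(U)\|_{L^p(2Q)}+\frac{|h|}{\ell(Q)}\|U-\bar U\|_{L^p(2Q)}\Bigr)
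\end{equation}
for all cubes $Q\subset\R^D$, all measurable $U:2Q\to K$ with $\Div F(U)\in L^p(2Q)$, all $\bar U\in K$ and all $h\in\R^D$ with $|h|\leq\ell(Q)/4$.
\end{enumerate}
\end{Thm}

\begin{Rmk}
For a solution of \eqref{sys} and $p=2$, the square of the first two terms on the right is at most $C(\e+|h|^2/\e)$ times the entropy dissipation. This is the rate $\min(\e|\xi|^2,\e^{-1})$ of the linear theory, now valid across shocks.
\end{Rmk}

In the next three theorems, we assume that (SK) and (R) hold on $\cO$.

\begin{Thm}\label{T2}
For every $K$ and $k\geq2$ there are $\delta_0,c,C>0$ with the following property. Let $Q$ be a cube with $\ell(Q)\geq\e$, let $U:4Q\to K$ be an entropy solution of \eqref{sys}, and let $\bar U\in K$ be an equilibrium such that
$$\delta:=\sup\bigl\{[U-\bar U]_{2,q}\ :\ q\subset4Q,\ \ell(q)=\e\bigr\}\leq\delta_0 .$$
Then \eqref{sys} has a classical solution $W\in C^\infty(Q)$ such that
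$$\sum_{j=0}^k\e^j\|\nabla_z^j(W-\bar U)\|_{L^\infty(Q)}\leq C\delta\qquad\hbox{and}\qquad[U-W]_{2,Q}\leq C\delta\,e^{-c\,\ell(Q)/\e}.$$
\end{Thm}

\begin{Rmk}
By Proposition \ref{examples}(a), this applies to every entropy solution of small amplitude of every system satisfying (H1)--(H3) and (SK). It also allows jumps of order one, provided they occupy a small fraction of each cube of side $\e$.
\end{Rmk}

We turn to the diffusive limit. It calls for the following counterpart of the structure condition of \cite{CBD}:
\begin{enumerate}
\item[(H4)] $F_1^k(E(u))=0$ for all $u\in\pi\cO$ and $1\leq k\leq d$.
\end{enumerate}
In the slow time variable, \eqref{sys} reads
\begin{equation}\label{slow}
\e\,\pa_tU+\sum_{k=1}^d\pa_kF^k(U)=\frac{S(U)}\e ,
\end{equation}
and \eqref{ent} is rescaled accordingly. With $\bar\eta=\eta\circ E$, $G^k=F^k_2\circ E$ and $\bar L=L\circ E$, the expected limit is
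\begin{equation}\label{par}
\pa_tu=\sum_{j,k=1}^d\pa_j\bigl(B^{jk}(u)\pa_ku\bigr),\qquad B^{jk}=(D^2\bar\eta)^{-1}(DG^j)^T\bar L^{-1}DG^k .
\end{equation}

\begin{Thm}\label{T3}
Assume (H4). Let $U^\e=(u^\e,v^\e)$, $\e\to0$, be entropy solutions of \eqref{slow} on an open set $\Omega\subset\R^D$, with values in a fixed $K$. Along a subsequence, the following holds.
\begin{enumerate}
\item[(1)] $U^\e\to E(u)$ strongly in $L^2_\loc(\Omega)$, where $u$ is a weak solution of \eqref{par} with $\nabla_xu\in L^2_\loc(\Omega)$. Moreover Darcy's law holds:
$$\e^{-1}w(U^\e)\rightharpoonup-\bar L(u)^{-1}\sum_{k=1}^d\pa_kG^k(u)\quad\hbox{weakly in }L^2_\loc(\Omega).$$
\item[(2)] There is a relatively closed set $\Sigma\subset\Omega$ of zero $d$-dimensional parabolic Hausdorff measure such that $u$ is continuous on $\Omega\setminus\Sigma$. If $n_1=1$, then $\Sigma$ is empty.
\item[(3)] For each open set $\Omega'\Subset\Omega\setminus\Sigma$ there are $c>0$ and, for small $\e$, functions $W^\e\in C^\infty(\Omega')$ converging uniformly to $E(u)$, with $\e^2\pa_tW^\e$ and $\e\nabla_xW^\e$ uniformly bounded, such that
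$$\|U^\e-W^\e\|_{L^2(\Omega')}+\Bigl\|\e\pa_tW^\e+\sum_{k=1}^d\pa_kF^k(W^\e)-\frac{S(W^\e)}\e\Bigr\|_{L^\infty(\Omega')}\leq e^{-c/\e}.$$
\end{enumerate}
\end{Thm}

\begin{Rmk}
No initial or boundary condition is used, so the data may be large, discontinuous, ill-prepared and without decay. For \eqref{euler}, the limit is $\pa_t\rho=\Delta P(\rho)$ and $\Sigma=\emptyset$. In particular, the set where $|\rho^\e-\rho|$ exceeds a fixed positive number has locally an exponentially small measure.
\end{Rmk}

In the hyperbolic scaling, (H4) is not assumed, and the expected limit is the equilibrium system
\begin{equation}\label{eq}
\pa_tu+\sum_{k=1}^d\pa_k\bar F^k(u)=0,\qquad\bar F^k=F^k_1\circ E .
\end{equation}

\begin{Thm}\label{T4}
Let $U^\e=(u^\e,v^\e)$, $\e\to0$, be entropy solutions of \eqref{sys} on an open set $\Omega$, with values in a fixed $K$. For every $C^2$ entropy pair $(a,b)$ of \eqref{eq} defined near $\pi K$, the sequence $\pa_ta(u^\e)+\dv b(u^\e)$ is precompact in $H^{-1}_\loc(\Omega)$. Assume further that one of the following holds:
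\begin{enumerate}
\item[(a)] $n_1=1$, and $\{\lambda:\zeta_0+\sum_{k\geq1}\zeta_k(\bar F^k)'(\lambda)=0\}$ is a null set for each $\zeta\neq0$;
\item[(b)] $d=1$, $n_1=2$, and \eqref{eq} is strictly hyperbolic and genuinely nonlinear on a rectangle in Riemann invariant coordinates whose interior contains $\pi K$.
\end{enumerate}
Then a subsequence of $U^\e$ converges strongly in $L^2_\loc(\Omega)$ to $E(u)$, where $u$ is a weak solution of \eqref{eq} satisfying $\Div J(E(u))\leq0$.
\end{Thm}

For instance, entropy solutions of \eqref{thermal} with $\tau^{\pm1}$, $\vartheta^{\pm1}$ and $\vv$ uniformly bounded converge, along a subsequence, to a weak solution of the isothermal Euler system. There is no restriction on their amplitude or total variation.

\begin{Rmk}
At large amplitude, (SK) alone is not enough. Take $d=1$, $n_1=n_2=2$, $G(u)=e^{u_1}(\cos u_2,\sin u_2)$ and
$$\pa_tu+\pa_x\bigl(DG(u)^Tv\bigr)=0,\qquad\pa_tv+\pa_xG(u)=-v/\e .$$
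Assumptions (H1)--(H4) and (SK) hold on $\R^4$ with $\eta=|U|^2/2$. For any measurable $A\subset\R$, the function $u=(0,2\pi\mathbf 1_A(x))$, $v=0$ is a stationary entropy solution for every $\e$. Choosing $A$ sparse contradicts the conclusion of Theorem \ref{T2}, and choosing it rapidly oscillating contradicts that of Theorem \ref{T3}.
\end{Rmk}

\section{An overview of the proofs}\label{s2}

\subsection{Low and high frequencies}
Condition (SK) says that the linearized system, restricted to equilibria, is an overdetermined \emph{elliptic} system in space-time. Condition (R) says that $U$ has small mean oscillation on every cube where $w(U)$ and the rescaled source are small, which is what linearization requires. For low frequencies, the source is not small on large cubes, but there it dominates the trivial bound that comes from $U\in L^\infty$. Balancing the two regimes gives a nonlinear Korn inequality. For high frequencies, the quadratic remainder is absorbed by means of the sharp maximal function, a device used in elliptic theory since \cite{Iw}.

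Inequality \eqref{main} is akin to the rigidity estimate of Friesecke, James and M\"uller \cite{FJM}. The passage from qualitative to quantitative rigidity for gradient inclusions is studied by Lamy, Lorent and Peng \cite{LLP} and by Borken \cite{Bor}. The latter uses a John--Nirenberg argument close in spirit to our Lemma \ref{conc}. Our setting differs by the source term, which breaks scale invariance, and by the possible existence of nonconstant local solutions.

\subsection{A smooth companion}
Two weak solutions cannot be compared by relative entropy. We therefore build a smooth function $V$ that solves the system with a feedback term driving its low frequencies toward those of $U$, as in data assimilation \cite{AOT}. The feedback damps the low frequencies of $U-V$, and hypocoercivity damps the others. An exponential weight in the manner of Agmon \cite{Ag} then shows that $U-V$, and hence the feedback itself, is exponentially small.

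\subsection{The relaxation limits}
In the diffusive scaling, \eqref{main} replaces the missing Caccioppoli inequality. A blow-up argument in the style of \cite{GG,AL} gives the decay of an excess down to the scale $\e$, where Theorem \ref{T2} takes over. In the hyperbolic scaling, \eqref{main} shows that $u^\e$, mollified at scale $\e$, obeys the same bounds as a vanishing viscosity approximation.

\section{Hypocoercivity in the $L^p$ framework}\label{s3}

We assume (SK) and (R), except in Subsection \ref{necessity}. Set
$$\Phi^k=F^k\circ E,\qquad\cA_{\bar u}=\sum_{k=0}^dD\Phi^k(\bar u)\pa_k\quad(\bar u\in\pi K).$$
The range of $DE$ is the kernel of $Dw$, so (SK) means that the symbol of $\cA_{\bar u}$ is injective. Lemma \ref{linear} therefore applies, uniformly in $\bar u$. We use the maximal functions
$$M_s\varphi(z)=\sup_{q\ni z}[\varphi]_{s,q},\qquad\varphi^\#_Q(z)=\sup_{z\in q\subset Q}\osc(\varphi,q),$$
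and recall that $M_s$ is bounded on $L^p$ for $p>s$.

\begin{Lem}\label{quant}
For $s>1$ and $\beta>0$ there are an integer $\Lambda\geq3$ and a constant $C_\beta$ such that every $U:\Lambda q\to K$ satisfies
$$\osc(U,q)\leq\beta+C_\beta\bigl([w(U)]_{s,\Lambda q}+\ell(q)[\Div F(U)]_{s,\Lambda q}\bigr).$$
\end{Lem}
\begin{proof}
By scaling, $q$ is the unit cube centered at $0$. Suppose that $U_j$ violates the inequality with $\Lambda=j$ and $C_\beta=j^{D+1}$. Since the left side is bounded, $w(U_j)$ and $\Div F(U_j)$ tend to $0$ in $L^s_\loc$. By (R), $\osc(U_j,q)\to0$ along a subsequence, whereas $\osc(U_j,q)>\beta$.
\end{proof}

\subsection{Low frequencies analysis}

\begin{Prop}\label{korn}
Let $1<p<\infty$. For every cube $Q_0$, every Lipschitz function $u:2Q_0\to\pi K$ and every constant $u_*$,
$$\|\nabla_zu\|_{L^p(Q_0)}\leq C\|\Div\Phi(u)\|_{L^p(2Q_0)}+C\ell(Q_0)^{-1}\|u-u_*\|_{L^p(2Q_0)}.$$
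\end{Prop}
\begin{proof}
Write $g=\Div\Phi(u)$ and $\nabla=\nabla_z$. Fix $1<s<s'<p$ and define $a$ by $1/a=1/s-1/s'$.

\smallbreak\noindent\emph{Step 1: Estimates on one cube.}
Let $q$ have side $r$ and let $\bar u=u_{3q}$. Then $|\cA_{\bar u}u|\leq|g|+C|u-\bar u||\nabla u|$. As $u$ is bounded, H\"older's inequality gives
$$[\cA_{\bar u}u]_{s,3q}\leq CI(q),\qquad I(q):=[g]_{s,3q}+\osc(u,3q)^{1/a}[\nabla u]_{s',3q}.$$
Apply Lemma \ref{linear}, rescaled, to $u-\bar u$ with $f=0$. Using also Poincar\'e's inequality, we get for $0<\theta<1$:
\begin{align}
[\nabla u]_{1,q}&\leq CI(q)+Cr^{-1}[u-\bar u]_{s,3q},\label{k1}\\
\osc(\nabla u,\theta q)&\leq C\theta^{-D}I(q)+C\theta[\nabla u]_{s,3q}.\label{k2}
\end{align}
For $\beta>0$, Lemma \ref{quant} applied to $E(u)$ gives, after renaming $\Lambda$ and $C_\beta$,
\begin{equation}\label{k3}
\osc(u,3q)\leq\beta+C_\beta\,r\,[g]_{s,\Lambda q}.
\end{equation}

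\smallbreak\noindent\emph{Step 2: A pointwise bound.}
Let $Q$ be a cube of side $R$ with $\Lambda Q\subset2Q_0$. For $z\in Q$, set
$$\mathfrak m=M_{s'}(\mathbf 1_{3Q}\nabla u)(z),\qquad\mathfrak g=M_s(\mathbf 1_{\Lambda Q}\,g)(z),\qquad\rho=\frac\beta{C_\beta\Lambda^D\mathfrak g}\in(0,\infty].$$
Let $q'\subset Q$ be a cube of side $r'$ containing $z$. There are three cases.

If $r'\geq\theta\rho$, split $q'$ into equal cubes $q$ of side $r\in[\theta\rho/2,\theta\rho]$. Almost every point belongs to at most $\Lambda^D$ of the cubes $\Lambda q$, and these lie in $\Lambda q'$. So \eqref{k3} shows that the average of $\osc(u,3q)$ over $q$ is at most $\beta+C_\beta r\Lambda^D\mathfrak g\leq2\beta$. We average \eqref{k1} over $q$, bound its last term by $C/r$, and use H\"older's inequality in $q$. This gives
$$[\nabla u]_{1,q'}\leq C\beta^{1/a}\mathfrak m+C\mathfrak g+\frac C{\theta\rho}\leq C\beta^{1/a}\mathfrak m+C_{\theta,\beta}\,\mathfrak g .$$

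If $\theta R/2<r'<\theta\rho$, then $\osc(u,3q')\leq2\beta$ by \eqref{k3}, and \eqref{k1} gives
$$[\nabla u]_{1,q'}\leq C\beta^{1/a}\mathfrak m+C\mathfrak g+C_\theta R^{-1}[u-u_*]_{p,3Q}.$$

If $r'<\theta\rho$ and $r'\leq\theta R/2$, take $q=\theta^{-1}q'$. Then $3q\subset3Q$, $\Lambda q\subset\Lambda Q$ and $\osc(u,3q)\leq2\beta$, so \eqref{k2} gives
$$\osc(\nabla u,q')\leq C(\theta+\theta^{-D}\beta^{1/a})\mathfrak m+C\theta^{-D}\mathfrak g .$$

The cube $q'=Q$ falls under one of the first two cases. Altogether,
$$(\nabla u)^\#_Q(z)+[\nabla u]_{1,Q}\leq C(\theta+\theta^{-D}\beta^{1/a})\mathfrak m+C_{\theta,\beta}\bigl(\mathfrak g+R^{-1}[u-u_*]_{p,3Q}\bigr),$$
where $C$ is independent of $\theta$ and $\beta$.

\smallbreak\noindent\emph{Step 3: Conclusion.}
Take $L^p(Q)$ norms and use \eqref{FS} and the maximal theorem. Choosing $\theta$ and then $\beta$ small, we obtain
$$\int_Q|\nabla u|^p\leq\gamma_0\int_{3Q}|\nabla u|^p+C\int_{\Lambda Q}\bigl(|g|^p+\ell(Q)^{-p}|u-u_*|^p\bigr),$$
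with the constant $\gamma_0$ of Lemma \ref{absorb}. That lemma completes the proof.
\end{proof}

\subsection{High frequencies analysis}

The next lemma allows us to treat quadratic terms as small without any smallness in $L^\infty$.

\begin{Lem}\label{conc}
For $1<p<\infty$ and $\gamma>0$ there are $\delta',\Lambda,C_\gamma>0$ with the following property. Let $1\leq\ell(q)\leq3$, $U:\Lambda q\to K$ and $V:q\to K$. Assume that $|V(z)-V(z')|\leq\delta'$ on $q$ and that $|(U-V)_q|\leq\delta'$. Then
$$\int_q|U-V|^{2p}\leq\gamma\int_q|U-V|^p+C_\gamma\int_{\Lambda q}\bigl(|w(U)|+|\Div F(U)|-\delta'\bigr)_+^p .$$
\end{Lem}
\begin{proof}
Fix $s\in(1,p)$ and $\beta>0$, take $\Lambda,C_\beta$ from Lemma \ref{quant}, and let $\delta'=\beta/(1+4C_\beta)$. Set $\varphi=(U-V)\mathbf 1_q$ and $b=(|w(U)|+|\Div F(U)|-\delta')_+\mathbf 1_{\Lambda q}$. Lemma \ref{quant}, applied to all subcubes of $q$, gives
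$$\varphi^\#_q\leq2\beta+4C_\beta M_sb .$$
We also have $\varphi^\#_q\leq2M_1\varphi\leq C$. Distinguishing whether or not $4C_\beta M_sb\leq2\beta$, we find
$$(\varphi^\#_q)^{2p}\leq(8\beta)^p(M_1\varphi)^p+C'_\beta(M_sb)^p .$$
Moreover $|\varphi_q|^{2p}\leq\beta^p\fint_q|\varphi|^p$. The claim follows from \eqref{FS} with exponent $2p$ and the maximal theorem, if $\beta$ is small enough.
\end{proof}

\subsection{The final estimate}

We prove \eqref{main} on a cube $Q_0$. By dilation we may take $|h|=1$. Write $w=w(U)$, $g=\Div F(U)$ and $u_*=\pi\bar U$, and extend $u$ by $u_*$ outside $2Q_0$. The subscript $\sigma$ denotes convolution with a nonnegative mollifier supported in the ball $B_\sigma$, $\sigma\leq1/2$, so that $u_\sigma$ takes values in $\pi K$. Set
$$a=|u-u_\sigma|^p+|\nabla u_\sigma|^p,\qquad f=\Phi(u)-F(U).$$
Then $|f|\leq C|w|$ and $\Div\Phi(u)=g+\Div f$.

Let $q$ be a unit cube with $3q\subset2Q_0$, and define
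$$\bar u=u_{3q},\qquad\cR(u)=\Phi(u)-\Phi(\bar u)-D\Phi(\bar u)(u-\bar u),\qquad N_q=\int_{3q}\bigl(|w|^p+|g|^p+|u-\bar u|^{2p}\bigr).$$
By Poincar\'e's inequality, $\int_{3q}|u-\bar u|^p\leq C\int_{3q}a$. Since $\cA_{\bar u}(u-\bar u)=g+\Div(f-\cR(u))$ and $|\cR(u)|\leq C|u-\bar u|^2$, Lemma \ref{linear} yields
\begin{equation}\label{f1}
\int_q|u-u_\sigma|^p\leq C\sigma^p\int_{3q}a+CN_q .
\end{equation}
Next, we have
$$\Div\Phi(u_\sigma)=g_\sigma+\Div f_\sigma+\Div\bigl(\cR(u_\sigma)-\cR(u)_\sigma\bigr).$$
On $q$, each term is at most $C_\sigma\int_{3q}(|g|+|w|+|u-\bar u|^2)$, whence
\begin{equation}\label{f2}
\int_q|\Div\Phi(u_\sigma)|^p\leq C_\sigma N_q .
\end{equation}
Finally, apply Lemma \ref{conc} on $3q$ with $V=U_{3q}$, and note that $|U-E(\bar u)|\leq C|u-\bar u|+C|w|$. For any $\gamma\in(0,1)$ there is $\Lambda$ such that, if $\Lambda q\subset2Q_0$,
\begin{equation}\label{f3}
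N_q\leq C\gamma\int_{3q}a+C_\gamma\int_{\Lambda q}(|w|^p+|g|^p).
\end{equation}

Let $Q$ be a cube with $\ell(Q)\geq4$ and $\Lambda'Q\subset2Q_0$, where $\Lambda'=\Lambda+3$. Apply Proposition \ref{korn} to $u_\sigma$ on $Q$, and sum \eqref{f1}--\eqref{f3} over the cubes $q$ of a unit grid that meet $2Q$. These satisfy $3q\subset3Q$, so
$$\int_Qa\leq(C\sigma^p+C_\sigma\gamma)\int_{3Q}a+C_{\sigma,\gamma}\int_{\Lambda'Q}\bigl(|w|^p+|g|^p+\ell(Q)^{-p}e\bigr),$$
where $e=|u-u_*|^p+|u-u_*|^p*\mathbf 1_{B_1}$. The same inequality is trivial for $\ell(Q)<4$, because $a\leq C_\sigma e$. Choose $\sigma$ and then $\gamma$ so that the first factor is at most $\gamma_0$. Lemma \ref{absorb} gives
$$\int_{\frac32Q_0}a\leq C\int_{2Q_0}\bigl(|w|^p+|g|^p+\ell(Q_0)^{-p}|u-u_*|^p\bigr).$$
The left side controls $\|u(\cdot+h)-u\|^p_{L^p(Q_0)}$. As $|U-E(u)|\leq C|w|$, this proves \eqref{main}.

\subsection{Necessity of the conditions}\label{necessity}

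Assume (ii), and let $U_j$ be as in (R). Inequality \eqref{main} with $p=s$ bounds $\|U_j(\cdot+h)-U_j\|_{L^s(Q)}$ by $o(1)+C|h|$ on every cube, uniformly for small $h$. Hence a subsequence converges in $L^s_\loc$, and its limit satisfies $w(U)=0$ and $\Div F(U)=0$ on $\R^D$. For $p>D$, \eqref{main} gives $\|U(\cdot+h)-U\|_{L^p(Q)}\leq C|h|\ell(Q)^{D/p-1}$. Letting $\ell(Q)\to\infty$ shows that $U$ is constant.

Suppose now that (SK) fails at $\bar U$, for some $\zeta$ and $a\neq0$. Take $U=\bar U+\kappa a\cos(\zeta\cdot z)$ and $h=\pi\zeta/|\zeta|^2$. Then $w(U)$ and $\Div F(U)$ are $O(\kappa^2)$, and \eqref{main} on large cubes yields $\kappa\leq C\kappa^2+C\kappa/\ell(Q)$. This is false for small $\kappa$ and large $Q$. Theorem \ref{T1} is proved.\qed

\section{Approximation by classical solutions}\label{s4}

This section proves Theorem \ref{T2}. By scaling, $\e=1$ and $Q=(-R,R)^D$. We may assume that $R$ is large, since otherwise $W=\bar U$ works. We enlarge $K$ so that it contains a ball of fixed radius around $\bar U$. The relative quantities are
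\begin{align*}
J^k(U|V)&=J^k(U)-J^k(V)-\nabla\eta(V)\cdot(F^k(U)-F^k(V)),\\
F^k(U|V)&=F^k(U)-F^k(V)-DF^k(V)(U-V).
\end{align*}
Both are $O(|U-V|^2)$, and $J^0(U|V)\simeq|U-V|^2$. With $H=D^2\eta(\bar U)$, assumption (H2) gives
\begin{equation}\label{diss}
Ha\cdot DS(\bar U)a\leq-c|Dw(\bar U)a|^2,\qquad|DS(\bar U)a|\leq C|Dw(\bar U)a| .
\end{equation}
Let $\Pi$ be the convolution \emph{in $x$} with an even function of $C_c^\infty(B_1)$ of integral $1$. Unlabeled norms are those of $L^2$.

\begin{Lem}\label{obs}
If $\psi\in L^2(\R^D)$ satisfies $\sum_{k=0}^dDF^k(\bar U)\pa_k\psi=g+\Div f+\psi_*(x)\delta_{t=T}$, then
$$\|\psi\|\leq C\bigl(\|Dw(\bar U)\psi\|+\|\Pi\psi\|+\|f\|+\|g\|+\|\psi_*\|_{L^2(\R^d)}\bigr).$$
\end{Lem}
\begin{proof}
The symbol $\widehat\Pi(\zeta)$ is at least $1/2$ near $\zeta=0$. Using (SK) elsewhere, we get for $a\in\mathbb C^n$
$$|a|\leq C\Bigl((1+|\zeta|)^{-1}\Bigl|\sum_k\zeta_kDF^k(\bar U)a\Bigr|+|Dw(\bar U)a|+|\widehat\Pi(\zeta)a|\Bigr).$$
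Conclude by Plancherel's theorem, since $\|\psi_*\delta_{t=T}\|_{H^{-1}(\R^D)}\leq C\|\psi_*\|_{L^2(\R^d)}$.
\end{proof}

\subsection{Construction of the smooth companion}

Let $\widetilde U$ be equal to $U$ on $3Q$ and to $\bar U$ elsewhere. Since $\Div J(U|\bar U)\leq0$ on $4Q$, the $L^2$ norm of $\widetilde U(t)-\bar U$ on unit balls of $\R^d$ is at most $C\delta$ for a.e.\ $t$. Thus $|\pa_x^\alpha\Pi^2(\widetilde U-\bar U)|\leq C_\alpha\delta$. Consider the Cauchy problem
\begin{equation}\label{nudge}
\Div F(V)=S(V)+\Pi^2(\widetilde U-V)\quad\hbox{on }(-3R,3R)\times\R^d,\qquad V|_{t=-3R}=\bar U .
\end{equation}
The last term is a bounded linear operator applied to $V-\bar U$, plus a forcing term that lies in every $H^j(\R^d)$. The classical theory of symmetrizable systems \cite{Maj} provides a solution with $Z=V-\bar U$ continuous in time with values in every $H^j$. It can be continued as long as $Z$ stays small in $W^{1,\infty}$. We claim that for any fixed $N>d/2+1$ and small enough $\delta_0$,
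\begin{equation}\label{Vbound}
a(T):=\sup_{t\leq T}\ \sup_{x_0\in\R^d}\|Z(t)\|_{H^N(B_1(x_0))}\leq C\delta .
\end{equation}
By continuity, it suffices to prove this when $a=a(T)$ is below a small fixed constant. The solution then exists up to $t=3R$.

For $|\alpha|\leq N$, the function $Z_\alpha=\pa_x^\alpha Z$ satisfies
$$\sum_{k=0}^dDF^k(V)\pa_kZ_\alpha=DS(\bar U)Z_\alpha-\Pi^2Z_\alpha+\pa_x^\alpha\Pi^2(\widetilde U-\bar U)+e_\alpha .$$
Moser's inequalities give $\|e_\alpha\|_{L^2(B)}\leq Ca\|Z\|_{H^N(B)}$ on unit balls $B$, and $|\nabla_zV|\leq C(a+\delta)$. Let $m(z)=e^{-\kappa|z-(T,x_0)|}$ with $\kappa\leq1$. This weight satisfies $|\nabla m|\leq\kappa m$, it varies by a bounded factor on unit balls, and $\|[\Pi,m]\varphi\|\leq C\kappa\|m\varphi\|$. Set $\psi_\alpha=mZ_\alpha\mathbf 1_{-3R<t<T}$ and
$$X=\sum_\alpha\|\psi_\alpha\|^2,\qquad Y=\sum_\alpha\Bigl(\|(mZ_\alpha)(T)\|^2_{L^2(\R^d)}+\|Dw(\bar U)\psi_\alpha\|^2+\|\Pi\psi_\alpha\|^2\Bigr).$$
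Multiply the equation by $m^2D^2\eta(V)Z_\alpha$ and integrate. Since $D^2\eta(V)=H+O(a)$, \eqref{diss} gives
$$Y\leq C(\kappa+a+\delta)X+C_\kappa\delta X^{1/2}.$$
On the other hand, $\psi_\alpha$ solves the equation of Lemma \ref{obs} with
$$f^k=(DF^k(\bar U)-DF^k(V))\psi_\alpha,\qquad\psi_*=-(mZ_\alpha)(T),\qquad\|g\|\leq CY^{1/2}+C(\kappa+a)X^{1/2}+C_\kappa\delta .$$
Therefore $X\leq CY+C(\kappa+a)^2X+C_\kappa\delta^2$. If $\kappa$, $a$ and $\delta$ are small, the two inequalities give $X+Y\leq C_\kappa\delta^2$. This bounds $\|Z(T)\|_{H^N(B_1(x_0))}$ by $C\delta$. The same holds at earlier times, and \eqref{Vbound} follows.

\subsection{The weighted relative entropy estimate}

Let $\varphi=\widetilde U-V$ and $\omega=w(U)-w(V)$. As $V$ is Lipschitz, \eqref{ent}, \eqref{nudge} and the symmetry of $D^2\eta\,DF^k$ give, on $3Q$,
\begin{multline*}
\Div J(U|V)\leq(\nabla\eta(U)-\nabla\eta(V))\cdot(S(U)-S(V))-D^2\eta(V)\varphi\cdot\Pi^2\varphi\\
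+\bigl(\nabla\eta(U)-\nabla\eta(V)-D^2\eta(V)\varphi\bigr)\cdot S(V)-\sum_{k=1}^d\pa_k(\nabla\eta(V))\cdot F^k(U|V).
\end{multline*}
By \eqref{Vbound}, the quantities $V-\bar U$, $\nabla_xV$ and $w(V)$ are $O(\delta)$. In particular
$$S(U)-S(V)=\bigl(0,-L(U)\omega+O(\delta|\varphi|)\bigr),$$
and we obtain
\begin{equation}\label{rel}
\Div J(U|V)+c|\omega|^2+H\varphi\cdot\Pi^2\varphi\leq C\delta\bigl(|\varphi|^2+|\varphi||\Pi^2\varphi|\bigr).
\end{equation}
With a new parameter $\kappa\leq1$, take now
$$m(z)=\bigl(e^{-\kappa\operatorname{dist}(z,2Q)}-e^{-\kappa R/2}\bigr)_+ .$$
This weight is supported within distance $R/2$ of $2Q$, and $|\nabla m|\leq\kappa(m+e^{-\kappa R/2})$. Define
$$X=\|m\varphi\|^2,\qquad Y=\|m\omega\|^2+\|\Pi(m\varphi)\|^2,\qquad\cE=e^{-\kappa R}\|\varphi\|^2_{L^2(3Q)}\leq C\delta^2R^De^{-\kappa R}.$$
We have $\|[\Pi^j,m]\varphi\|^2\leq C\kappa^2(X+\cE)$ for $j=1,2$. Testing \eqref{rel} with $m^2$ thus gives
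\begin{equation}\label{Y}
Y\leq C(\kappa+\delta)(X+\cE).
\end{equation}
Next, $\Div(F(U)-F(V))=S(U)-S(V)-\Pi^2\varphi$ on $3Q$, and
$$|F(U)-F(V)-DF(\bar U)\varphi|+|\omega-Dw(\bar U)\varphi|\leq C(\delta+|\varphi|)|\varphi| .$$
Lemma \ref{obs}, applied to $m\varphi$, therefore yields
$$X\leq CY+C(\kappa+\delta)^2(X+\cE)+C\int m^2|\varphi|^4 .$$
For the last term we use Lemma \ref{conc} with $p=2$ on each cube $q$ of a unit grid that meets the support of $m$. Note that $|w(U)|+|\Div F(U)|\leq C|\omega|+C\delta$. Given $\gamma>0$, if $\delta$ is small and $R$ is large, we get
$$\int_q|\varphi|^4\leq\gamma\int_q|\varphi|^2+C_\gamma\int_{\Lambda q}|\omega|^2 .$$
Multiplying by $\sup_qm^2$ and summing gives $\int m^2|\varphi|^4\leq C\gamma X+C_\gamma(Y+\cE)$. Together with \eqref{Y}, this shows that
$$X\leq\bigl(C\gamma+C_\gamma(\kappa+\delta)\bigr)X+C_\gamma\cE .$$
Choose $\gamma$, then $\kappa$, then $\delta_0$ small. We obtain $X\leq C\cE$. Since $m\geq1/2$ on $2Q$ for large $R$,
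\begin{equation}\label{close}
\|U-V\|_{L^2(2Q)}\leq C\delta e^{-cR},
\end{equation}
where $c>0$ does not depend on $\delta$.

\subsection{Removing the feedback}

Fix an integer $j>k+d/2+1$, and take $N>j+1+d/2$ in \eqref{Vbound}. Let $\chi(x)$ be a cut-off with uniformly bounded derivatives, equal to $1$ on $(-R,R)^d$ and supported in $(-3R/2,3R/2)^d$. Define $W$ by
$$\Div F(W)=S(W)+(1-\chi)\Pi^2\varphi\quad\hbox{on }(-R,R)\times\R^d,\qquad W|_{t=-R}=V|_{t=-R}.$$
Then $W$ is a smooth solution of \eqref{sys} in $Q$ for as long as it exists. The equations for $W$ and $V$ differ by $\chi\Pi^2\varphi$. By \eqref{close}, this term has norm at most $C\delta R^{1/2}e^{-cR}$ in $L^1(-R,R;H^j)$.

Now $V-\bar U=O(\delta)$ in $W^{j+1,\infty}(\R^d)$, and $DS(\bar U)$ is dissipative by \eqref{diss}. As long as $\|W-V\|_{H^j}\leq\delta$, the standard $H^j$ energy estimate with symmetrizer $D^2\eta(W)$ therefore has growth rate at most $C\delta$. Hence
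$$\|(W-V)(t)\|_{H^j}\leq C\delta R^{1/2}e^{C\delta R-cR}\leq\tfrac12\,\delta e^{-cR/2}$$
for small $\delta_0$ and large $R$. So $W$ exists up to $t=R$. This bound, with \eqref{Vbound} and \eqref{close}, gives the conclusions of Theorem \ref{T2}; time derivatives of $W$ are read from the equation.\qed

\section{Relaxation limits}\label{s5}

Assumption (H4) is in force in the first two subsections.

\subsection{Uniform estimates and derivation of the parabolic system}

\begin{Lem}\label{struct}
For $1\leq k\leq d$, we have $F^k_1(U)=M^k(U)w(U)$, where $M^k$ is continuous and $M^k\circ E=(D^2\bar\eta)^{-1}(DG^k)^T$. Furthermore, for $U\in K$ and every equilibrium $\bar U\in K$,
\begin{equation}\label{flux}
|J^k(U|\bar U)|\leq C|w(U)|\,|U-\bar U| .
\end{equation}
\end{Lem}
\begin{proof}
Both $F^k_1$ and $w$ vanish at $E(u)$, and $D^2_v\eta>0$. Taylor's formula in $v$ gives the factorization, with $M^k=D_vF^k_1(D_v^2\eta)^{-1}$ at equilibria. At $E(u)$, consider $X=DE(u)a$ and $Y=(0,(D_v^2\eta)^{-1}b)$. Then
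$$D^2\eta\,X=(D^2\bar\eta\,a,0),\quad DF^kX=(0,DG^ka),\quad D^2\eta\,Y=(*,b),\quad DF^kY=(M^kb,*).$$
The symmetry of $D^2\eta\,DF^k$ gives $D^2\bar\eta\,a\cdot M^kb=b\cdot DG^ka$, which is the stated formula.

The differential of $J^k(\cdot|\bar U)$ is $(D\eta(U)-D\eta(\bar U))DF^k(U)$. It is $O(|U-\bar U|)$, and by (H4) it vanishes along the equilibrium manifold. Thus $J^k(E(u)|\bar U)=0$, and \eqref{flux} follows by integrating from $E(u)$ to $U$.
\end{proof}

By (SK), the matrix $\sum_k\xi_kDG^k$ is injective for $\xi\neq0$. Consequently $D^2\bar\eta\sum B^{jk}\xi_j\xi_k$ has a positive definite symmetric part, that is, \eqref{par} is parabolic.

\begin{Lem}\label{unif}
Let $U:\Omega\to K$ be an entropy solution of \eqref{slow}, with $\Omega$ bounded and $\e\leq1$. Let $\bar u\in\pi K$ and $\lambda\geq\|U-E(\bar u)\|_{L^2(\Omega)}$. For $\Omega'\Subset\Omega$ and small $y\in\R^d$,
$$\|w(U)\|_{L^2(\Omega')}\leq C\e\lambda,\qquad\|U(t,x+y)-U(t,x)\|_{L^2(\Omega')}\leq C(\e+|y|)\lambda ,$$
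where $C$ depends only on $K$, $\Omega$ and $\Omega'$.
\end{Lem}
\begin{proof}
With $\bar U=E(\bar u)$, the entropy inequality reads
$$\e\pa_tJ^0(U|\bar U)+\sum_{k\geq1}\pa_kJ^k(U|\bar U)\leq-c\,\e^{-1}|w|^2 .$$
Testing with the square of a cut-off $\chi$ and using \eqref{flux} gives $\e^{-1}\|\chi w\|^2\leq C\e\lambda^2+C\lambda\|\chi w\|$. This is the first bound. In the variables $(t/\e,x)$ we have $|\Div F(U)|\leq C|w|/\e$. The second bound follows by applying \eqref{main} with $p=2$ on a grid of cubes of small fixed side in these variables, and summing the squares.
\end{proof}

Consider a sequence as in Lemma \ref{unif} with $\e\to0$, where $\bar u$ and $\lambda>0$ may depend on $\e$. Set
$$\varphi^\e=\frac{u^\e-\bar u}\lambda,\qquad\omega^\e=\frac{w(U^\e)}{\e\lambda}.$$
Both are bounded in $L^2_\loc$. By Lemma \ref{struct}, System \eqref{slow} becomes
\begin{equation}\label{two}
\begin{aligned}
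&\pa_t\varphi^\e+\sum_{k\geq1}\pa_k\bigl(M^k(U^\e)\omega^\e\bigr)=0,\\
&L(U^\e)\omega^\e+\sum_{k\geq1}\pa_k\frac{G^k(u^\e)-G^k(\bar u)}\lambda=O(\e)\quad\hbox{in }H^{-1}_\loc .
\end{aligned}
\end{equation}
The mollification of $\varphi^\e$ in $x$ at scale $\sigma$ differs from $\varphi^\e$ by $O(\e+\sigma)$ in $L^2_\loc$. For fixed $\sigma$, it is bounded in $H^1_\loc(\Omega)$ by the first equation. So, along a subsequence, $\varphi^\e\to\varphi$ strongly and $\omega^\e\rightharpoonup\omega$ weakly in $L^2_\loc$. Lemma \ref{unif} also gives $\nabla_x\varphi\in L^2_\loc$.

The coefficients $M^k(U^\e)$ and $L(U^\e)$ are bounded and converge in measure, so we can pass to the limit in \eqref{two}. With $\bar u$ and $\lambda$ fixed, and exhausting $\Omega$ by bounded sets, this proves part (1) of Theorem \ref{T3}. If instead $\lambda\to0$ and $\bar u\to u_*$, we obtain the linear system
\begin{equation}\label{lin}
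\pa_t\varphi=\sum_{j,k=1}^dB^{jk}(u_*)\pa_j\pa_k\varphi .
\end{equation}

\subsection{Partial regularity}

Let $\cC_r(z)=z+(-r^2,r^2)\times(-r,r)^d$, and define the excess
$$X(U;z,r)=\min_{\bar u\in\pi K}\fint_{\cC_r(z)}|U-E(\bar u)|^2 .$$

\begin{Lem}\label{decay}
There are $\theta\in(0,1/2)$ and $\delta_1,\e_1>0$ such that every entropy solution $U:\cC_r(z)\to K$ of \eqref{slow} with $\e\leq\e_1r$ and $X(U;z,r)\leq\delta_1$ satisfies
$$X(U;z,\theta r)\leq\theta X(U;z,r).$$
\end{Lem}
\begin{proof}
Parabolic rescaling changes $\e$ into $\e/r$, so we may take $r=1$ and $z=0$. Fix $\theta$, and suppose that no $\delta_1,\e_1$ work. Then there is a sequence with $\e\to0$ and $0<X(U^\e;0,1)\to0$ that violates the conclusion. Let $\bar u$ achieve the minimum, and take $\lambda=\|U^\e-E(\bar u)\|_{L^2(\cC_1)}$. As shown above, along a subsequence $\varphi^\e$ converges in $L^2_\loc(\cC_1)$ to a solution $\varphi$ of \eqref{lin} with $\|\varphi\|_{L^2(\cC_1)}\leq1$, and $w(U^\e)/\lambda\to0$. Interior estimates for parabolic systems with constant coefficients bound $\nabla_z\varphi$ on $\cC_{1/2}$, uniformly in $u_*\in\pi K$. Hence
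$$\theta\leq\limsup\frac{X(U^\e;0,\theta)}{X(U^\e;0,1)}\leq C\fint_{\cC_\theta}|\varphi-\varphi_{\cC_\theta}|^2\leq C'\theta^2,$$
with $C'$ independent of $\theta$. This is a contradiction if $\theta<1/C'$.
\end{proof}

We now prove parts (2) and (3) of Theorem \ref{T3}.

\smallbreak\noindent\emph{Step 1: The singular set.}
Let $\Omega\setminus\Sigma$ be the open set of points $z$ such that $X(E(u);z,r)<\delta_1$ for some $r$ with $\cC_r(z)\Subset\Omega$. The Poincar\'e inequality for solutions of \eqref{par} gives
$$X(E(u);z,r)\leq Cr^{-d}\int_{\cC_r(z)}|\nabla_xu|^2 .$$
Thus $\liminf_{r\to0}r^{-d}\int_{\cC_r(z)}|\nabla_xu|^2>0$ on $\Sigma$. By the usual Vitali covering argument, $\Sigma$ has zero $d$-dimensional parabolic measure. If $n_1=1$, then $u$ is continuous by the De Giorgi--Nash theorem, so $\Sigma=\emptyset$.

\smallbreak\noindent\emph{Step 2: Down to the scale $\e$.}
Let $z_0\notin\Sigma$, with corresponding radius $r$. By strong convergence, $X(U^\e;z,r)\leq\delta_1$ for all $z$ near $z_0$ and all small $\e$. Iterating Lemma \ref{decay}, we get
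$$X(U^\e;z,\rho)\leq C\rho\qquad\hbox{for }\e\leq\rho\leq r .$$
Letting $\e\to0$, Campanato's criterion shows that $u$ is H\"older continuous near $z_0$. Comparing the means of $u^\e$ on dyadic cylinders between the scales $\e$ and $\rho$, we also find
$$[U^\e-E(u(z))]_{2,\cC_\e(z)}\leq C\rho^{1/2}+C|(u^\e-u)_{\cC_\rho(z)}| .$$
Let $\e\to0$ and then $\rho\to0$. It follows that
\begin{equation}\label{cell}
[U^\e-E(u(z))]_{2,\cC_\e(z)}\to0\quad\hbox{locally uniformly for }z\in\Omega\setminus\Sigma .
\end{equation}

\smallbreak\noindent\emph{Step 3: Construction of $W^\e$.}
In the fast variables $(t/\e^2,x/\e)$, System \eqref{slow} is \eqref{sys} with relaxation time $1$. The cylinders $\cC_\e(z)$ become cubes of side $2$, and the boxes
$$\mathcal B_\rho(z)=z+(-\e\rho,\e\rho)\times(-\rho,\rho)^d$$
become cubes of side $2\rho/\e$. Fix $\rho$ small. By \eqref{cell} and the continuity of $u$, Theorem \ref{T2} applies on $\mathcal B_\rho(z)$ with $\bar U=E(u(z))$, for all $z\in\overline{\Omega'}$ and all small $\e$. It provides classical solutions $W_z$ that are bounded in $C^2$ in the fast variables and satisfy $\|U^\e-W_z\|_{L^2(\mathcal B_\rho(z))}\leq Ce^{-c/\e}$.

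Cover $\overline{\Omega'}$ by $O(1/\e)$ boxes $\mathcal B_{\rho/4}(z_i)$. Take a partition of unity $(\chi_i)$ on their union, with $\chi_i$ supported in $\mathcal B_{\rho/2}(z_i)$, bounded overlap, and bounded derivatives in the fast variables. Set $W^\e=\sum_i\chi_iW_{z_i}$.

On overlaps, $W_{z_i}-W_{z_j}$ is exponentially small in $L^2$ and bounded in $C^2$. By interpolation it is exponentially small in $C^1$. So $W^\e$ is locally exponentially close in $C^1$ to an exact solution, which gives the estimate in part (3) after decreasing $c$. Finally, \eqref{cell} holds for each $W_{z_i}$ in place of $U^\e$, for $z\in\mathcal B_{\rho/2}(z_i)$. As these functions are uniformly Lipschitz in the fast variables, $W^\e\to E(u)$ uniformly. Theorem \ref{T3} is proved.\qed

\subsection{The hyperbolic limit}

We prove Theorem \ref{T4}; all norms below are local. Inequality \eqref{ent} gives $\|w(U^\e)\|_{L^2}\leq C\sqrt\e$. Then \eqref{main} yields
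$$\|U^\e(\cdot+h)-U^\e\|_{L^2}\leq C\sqrt\e\qquad\hbox{for }|h|\leq\e .$$
Let $\tilde u=\varrho_\e*u^\e$, where $\varrho_\e\geq0$ is a space-time mollifier at scale $\e$, and let $r^k=\bar F^k(\tilde u)-\varrho_\e*F_1^k(U^\e)$. We obtain
\begin{equation}\label{visc}
\pa_t\tilde u+\dv\bar F(\tilde u)=\dv r,\qquad\|u^\e-\tilde u\|_{L^2}+\|r\|_{L^2}+\e\|\nabla\tilde u\|_{L^2}\leq C\sqrt\e .
\end{equation}
For an entropy pair $(a,b)$, it follows that
$$\pa_ta(\tilde u)+\dv b(\tilde u)=\dv\bigl(Da(\tilde u)r\bigr)-\sum_{k\geq1}D^2a(\tilde u)\pa_k\tilde u\cdot r^k .$$
The first term tends to $0$ in $H^{-1}$ and the second is bounded in $L^1$. By Murat's lemma the left side is precompact in $H^{-1}$. By \eqref{visc}, the same holds with $u^\e$ in place of $\tilde u$.

In case (b), DiPerna's theorem \cite{DiP} states that a bounded sequence whose entropy productions are precompact in $H^{-1}_\loc$ has an a.e.\ convergent subsequence.

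In case (a), we argue as in \cite{HT}. The function $\chi=\mathbf 1_{\lambda<\tilde u}$ solves
$$\pa_t\chi+\bar F'(\lambda)\cdot\nabla_x\chi=-\pa_\lambda\dv(\chi r)+\pa_\lambda\bigl(\delta_{\lambda=\tilde u}\,r\cdot\nabla_x\tilde u\bigr).$$
Here $\chi r\to0$ in $L^2$, and the measures in the last term are bounded, hence precompact in $W^{-1,s}$ for $s>1$ close to $1$. The right side is thus a sum of $\lambda$-derivatives of terms carrying at most one derivative in $z$ of sequences that are precompact in $L^s$. Under the nondegeneracy condition (a), the averaging lemma of Perthame and Souganidis \cite{PS} then states that the $\lambda$-averages of $\chi$ are precompact in $L^s_\loc$. Hence so are $\tilde u$ and $u^\e$.

In both cases $U^\e\to E(u)$ in $L^2_\loc$ along a subsequence. It remains to pass to the limit in the first block of \eqref{sys} and in \eqref{ent}.\qed

\section{Appendix}

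We use two classical results. The local Fefferman--Stein inequality (\cite{FSt}, \cite[Chap.~6]{GM}) states that for $1<p<\infty$,
\begin{equation}\label{FS}
\|\varphi-\varphi_Q\|_{L^p(Q)}\leq C(p,D)\|\varphi^\#_Q\|_{L^p(Q)}.
\end{equation}
Murat's lemma (see \cite{Daf}) states that a sequence is precompact in $H^{-1}_\loc$ if it is bounded in $W^{-1,\infty}_\loc$ and is the sum of a sequence precompact in $H^{-1}_\loc$ and a sequence bounded in $L^1_\loc$.

\begin{Lem}\label{linear}
Let $\cA=\sum_kA^k\pa_k$ have constant coefficients and an injective symbol. Let $1<s<\infty$, let $q$ be a unit cube, and assume that $\cA\varphi=g+\Div f$ on $3q$. Then $\varphi=\varphi_1+\varphi_2+\varphi_3$ on $2q$, where
$$\|\varphi_1\|_{L^s(2q)}\leq C\|f\|_{L^s(3q)},\qquad\|\nabla\varphi_2\|_{L^s(2q)}\leq C\|g\|_{L^s(3q)},\qquad\|\varphi_3\|_{C^2(2q)}\leq C\|(\varphi,f)\|_{L^s(3q)}.$$
The constant is uniform on compact families of such operators.
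\end{Lem}
\begin{proof}
Let $A(\zeta)=\sum_k\zeta_kA^k$, and let $\phi\in C_c^\infty$ be equal to $1$ near $0$. The Fourier multiplier $\Gamma$ with symbol $-i(1-\phi)(A^TA)^{-1}A^T$ has order $-1$, and $\Gamma\cA=\mathrm{Id}-\phi(D)$. Take $\chi\in C_c^\infty(3q)$ equal to $1$ on $\frac52q$. Then
$$\cA(\chi\varphi)=\chi g+\Div(\chi f)+e,\qquad e=\sum_k\pa_k\chi\,(A^k\varphi-f^k).$$
Set $\varphi_1=\Gamma\Div(\chi f)$, $\varphi_2=\Gamma(\chi g)$ and $\varphi_3=\Gamma e+\phi(D)(\chi\varphi)$. The first two bounds follow from Mikhlin's theorem. The third holds because the kernel of $\Gamma$ is smooth away from the origin and $e$ vanishes on $\frac52q$.
\end{proof}

The following is a form of Simon's absorption lemma \cite{Sim}.

\begin{Lem}\label{absorb}
Let $\gamma_0=\frac12\,5^{-p-D}$ and $\Lambda\geq3$. Let $a,b,e\geq0$ be integrable on $2Q_0$, and assume that
$$\int_Qa\leq\gamma_0\int_{3Q}a+\int_{\Lambda Q}\bigl(b+\ell(Q)^{-p}e\bigr)\qquad\hbox{whenever }\Lambda Q\subset2Q_0 .$$
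Then $\int_{\frac32Q_0}a\leq C(\Lambda,p,D)\int_{2Q_0}\bigl(b+\ell(Q_0)^{-p}e\bigr)$.
\end{Lem}
\begin{proof}
Let $Q_1$ have its center in $\frac32Q_0$ and side $\ell(Q_0)/(2\Lambda)$. Set
$$N=\sup_{2Q\subset Q_1}\ell(Q)^p\int_Qa<\infty,\qquad Y=\int_{2Q_0}\bigl(\ell(Q_0)^pb+e\bigr).$$
If $2Q\subset Q_1$, split $Q$ into $5^D$ equal cubes $Q'$. They satisfy $6Q'\subset Q_1$, so the assumption gives $N\leq5^{p+D}(\gamma_0N+Y)$. Hence $N\leq CY$. Finally, cover $\frac32Q_0$ by a bounded number of cubes $\frac12Q_1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{examples}]
Let $U_j$ be a sequence as in (R). By Murat's lemma $\Div F(U_j)\to0$ in $H^{-1}_\loc$. Since $U_j-E(u_j)\to0$ in $L^2_\loc$, we deduce
\begin{equation}\label{Hm}
\Div\Phi(u_j)\to0\quad\hbox{in }H^{-1}_\loc(\R^D).
\end{equation}
It suffices to show that a subsequence of $u_j$ converges to a constant.

\smallbreak\noindent(a) Let $\bar U=(\bar u,\bar v)$ be the given equilibrium, and take $\cO=\{|u-\bar u|<\kappa,\ |v-\bar v|<C\kappa\}$. For suitable $C$ and small $\kappa$, (H3) and (SK) hold on $\cO$. The map $u\mapsto\Phi(u)-D\Phi(\bar u)u$ has Lipschitz constant $O(\kappa)$ on $\pi\cO$. Define
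$$o(q)=\limsup_j\,[u_j-(u_j)_q]_{2,q}.$$
Apply Lemma \ref{linear} to $u_j-(u_j)_{3q}$, with $\cA_{\bar u}$, $s=2$ and $g=0$. In view of \eqref{Hm}, for every cube $q$,
$$o(\theta q)\leq C(\theta+\kappa\theta^{-D/2})\,o(3q)\leq\tfrac12\,o(3q),$$
if $\theta$ and then $\kappa$ are small. As $o$ is bounded, it vanishes identically, and (R) follows.

\smallbreak\noindent(b) Condition (SK) holds because $Db$ is invertible. Here \eqref{Hm} says that $\pa_tu_j$ and $\nabla_xb(u_j)$ tend to $0$ in $H^{-1}_\loc$. Along a subsequence, $u_j\rightharpoonup u(x)$ and $b(u_j)\rightharpoonup\bar b(t)$. The div-curl lemma gives $u_j\cdot b(u_j)\rightharpoonup u\cdot\bar b$, whence
$$(b(u_j)-b(u))\cdot(u_j-u)\rightharpoonup0 .$$
By strict monotonicity, $u_j\to u$ strongly. Then $b(u(x))=\bar b(t)$, so $u$ is constant.

\smallbreak\noindent(c) The system is $\pa_tf_i+c_i\cdot\nabla f_i=\e^{-1}\mathcal Q_i(f)$, where $\mathcal Q$ is a positive combination of terms $(f_if_j-f_kf_l)\nu$ with $\nu=e_k+e_l-e_i-e_j$. Let $\mathcal N$ be the orthogonal complement of these vectors $\nu$. Take $\eta=\sum_i(f_i\log f_i-f_i)$, and use orthonormal coordinates adapted to $\mathcal N\oplus\mathcal N^\perp$. Then $w$ is the projection of $\log f$ on $\mathcal N^\perp$.

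As in \cite{Yong2}, (H2) holds because $f_kf_l-f_if_j$ is a smooth positive multiple of $\nu\cdot\log f$. Assumption (H3) follows by minimizing $\eta$ at fixed $u$. At any Maxwellian, (SK) is equivalent to the injectivity of the symbol of
$$\cA:y\mapsto\bigl((\pa_t+c_i\cdot\nabla)y_i\bigr)_i\quad\hbox{on $\mathcal N$-valued functions.}$$
For a sequence as in (R), the chain rule along straight lines shows that $(\pa_t+c_i\cdot\nabla)\log f_i\to0$ in $L^s_\loc$. So the projection $y$ of $\log f$ on $\mathcal N$ is bounded and satisfies $\cA y\to0$ in $H^{-1}_\loc$. The argument of (a), with $\kappa=0$, concludes.

\smallbreak\noindent(d) Letting $U'\to U$ gives $\Theta a\cdot DF^1(U)a\geq c|a|^2$ for $a\in\ker Dw(U)$. Since $\Theta a\cdot a=0$, (SK) follows. By \eqref{Hm} and the div-curl lemma, the Young measure $\mu$ of a subsequence of $E(u_j)$ satisfies
$$\iint\Theta(U-U')\cdot(F^1(U)-F^1(U'))\,d\mu(U)\,d\mu(U')=0 .$$
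It is therefore a Dirac mass. The strong limit $U$ is equilibrium-valued and solves $\Div F(U)=0$ on $\R^2$.

Write $U=\pa_x\alpha$ and $F^1(U)=-\pa_t\alpha$, and let $\psi=\alpha(\cdot+h)-\alpha$, which is bounded and Lipschitz. Then
$$c'|\nabla_z\psi|^2\leq-\Theta\pa_x\psi\cdot\pa_t\psi=\tfrac12\pa_t(\Theta\psi\cdot\pa_x\psi)-\tfrac12\pa_x(\Theta\psi\cdot\pa_t\psi).$$
Testing with $\chi^2$ gives $\int\chi^2|\nabla\psi|^2\leq C\|\psi\|^2_{L^\infty}\int|\nabla\chi|^2$. Logarithmic cut-offs in the plane show that $\nabla\psi=0$ for every $h$. Thus $U$ is constant.

\smallbreak
It remains to check that \eqref{thermal} belongs to this class. Take $U=(\tau,\vv,\mathsf e)$ with $\mathsf e=\vv^2/2+c_v\vartheta$, and $\eta=\mathsf e-c_v\log\vartheta-\log\tau$. Then $w=1-1/\vartheta$ and $L=\vartheta$. For two equilibria, denote differences by $\Delta$, and let $m_{ij}=\Delta U_i\,\Delta F^1_j-\Delta U_j\,\Delta F^1_i$. We find
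$$m_{12}=(\Delta\vv)^2-\frac{(\Delta\tau)^2}{\tau\tau'},\qquad m_{23}=\frac{p+p'}2(\Delta\vv)^2 .$$
For large $M$, the combination $Mm_{23}-m_{12}$ is coercive on $K$, which provides $\Theta$.
\end{proof}

\end{document}
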